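\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Osc}{\operatorname{Osc}}
\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\app}{\mathrm{app}}

\title{Finite-time blow-up for the Navier-Stokes-Maxwell equations with the Hall effect in two and three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the incompressible Navier-Stokes-Maxwell equations with the generalized Ohm's law in $\R^d$, $d\in\{2,3\}$, with velocity dissipation $(-\Delta)^\alpha$. Without the Hall term, smooth solutions are global for $\alpha=\frac d2$, which in the plane is the usual viscosity. With the Hall term, global smooth solutions were known for small data, and the case of large data was open. We show that global regularity fails in both dimensions, for every $\alpha\ge1$ and for all positive values of the viscosity, the conductivity, the Hall constant and the speed of light. More precisely, we construct smooth, compactly supported data of arbitrarily small energy for which the electric current blows up in finite time along a light ray, while the velocity stays bounded. No external force is used. In two dimensions the solutions are planar, with a magnetic field normal to the plane. The proof builds a sequence of nested electromagnetic wave packets, each of which drives an electron jet that amplifies the next one.
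\end{abstract}

\tableofcontents
\allowdisplaybreaks

\section{Introduction}

\subsection{The system}

We are concerned with the incompressible Navier-Stokes-Maxwell equations with the generalized Ohm's law,
\begin{equation}\label{GO}\tag{NSM-GO}
\left\{\begin{aligned}
\partial_tu+u\cdot\nabla u+\nabla\pi_1&=-\nu(-\Delta)^\alpha u+j\times B,\\
\frac1c\partial_tE-\nabla\times B&=-j,\\
\frac1c\partial_tB+\nabla\times E&=0,\\
j+\kappa\, j\times B&=\sigma(cE+u\times B-\nabla\pi_2),\\
\dv u=\dv j=\dv E&=\dv B=0.
\end{aligned}\right.
\end{equation}
The velocity $u$, the electric and magnetic fields $E,B$ and the current $j$ are $\R^3$-valued functions of $(t,x)\in[0,\infty)\times\R^d$, and $\pi_1,\pi_2$ are scalar pressures. We take $d\in\{2,3\}$, with $\partial_3=0$ if $d=2$. The positive constants $\nu,\sigma,c,\kappa$ are the viscosity, the conductivity, the speed of light and the Hall constant. The Cauchy datum is the value of $U:=(u,E,B)$ at $t=0$, since Ohm's law determines $j$ from $U$ (Lemma \ref{lem-ohm}). For the derivation of the model from kinetic and two-fluid equations, see \cite{ADFL,JM,PWX}.

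In terms of the Leray projection $\PP$ and the \emph{electron velocity}
\[
w:=u-\frac\kappa\sigma\,j,
\]
Ohm's law reads $j=\sigma(cE+\PP(w\times B))$. The Hall term does no work, and smooth solutions satisfy
\[
\frac12\frac{d}{dt}\|(u,E,B)\|_{L^2}^2+\nu\|(-\Delta)^{\alpha/2}u\|_{L^2}^2+\frac1\sigma\|j\|_{L^2}^2=0 .
\]
Dropping the displacement current $\frac1c\partial_tE$ gives $j=\nabla\times B$, and \eqref{GO} becomes the viscous and resistive Hall-magnetohydrodynamics (Hall-MHD) system.

\subsection{The state of the art}

\textbf{A. The case $\kappa=0$.} For $d=2$ and $\alpha=1$, Masmoudi \cite{Masmoudi} proved that regular solutions are global for data of any size. The two-dimensional theory was extended in \cite{AG,GIM,MZ}. Wen and Ye \cite{WY} obtained global regularity for $\alpha=\frac d2$, and even for a logarithmically weaker dissipation. These results are stated for Ohm's law without the pressure $\pi_2$. As noted in \cite[Section 1.2]{KLN}, the solenoidal law can be treated by the same methods. The viscous two-fluid system, in which both species have inertia, is also globally well-posed in the plane \cite{GISY}.

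\medskip\noindent
\textbf{B. The case $\kappa>0$.} Peng, Wang and Xu \cite{PWX} studied the limit from \eqref{GO} to Hall-MHD. The work closest to ours is that of Kang, Lee and Nguyen \cite{KLN}. For $\alpha=1$, $c\ge1$ and $d\in\{2,3\}$, they proved global well-posedness for small data in $H^{s-1}\times H^s\times H^s$ with $s>\frac d2$. They also proved local well-posedness for large data. They restrict the global theory to small data and point out that the large-data problem is unresolved already for Hall-MHD with $d=2$; on that problem see \cite{CDL,RY}. To our knowledge, neither global regularity nor blow-up has been established for large solutions of \eqref{GO}, for any $\alpha\ge1$, in either dimension.

\medskip\noindent
\textbf{C. Blow-up by successive amplification.} C\'ordoba and Mart\'inez-Zoroa \cite{CMZ1,CMZ2} constructed singularities for the forced Euler and porous media equations from infinitely many layers, each of which amplifies the next. Cascades of this type have since produced blow-up for the unforced three-dimensional Euler equations from smooth data \cite{OpenAI,Zheng,ABC}. There the amplifier is the velocity gradient of the earlier layers. In our construction the velocity is passive and the amplifier is a mean electric current.

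\subsection{Main results}

We write $H^\infty:=\bigcap_mH^m(\R^d)$ and denote by $e_1,e_2,e_3$ the standard basis of $\R^3$. Our first result answers the question of global regularity for \eqref{GO} in the negative.

\begin{theorem}[Failure of global regularity]\label{theo1}
Let $d\in\{2,3\}$, $\alpha\ge1$ and $c,\kappa,\nu,\sigma>0$. For every $\eta>0$ there are $T\in(0,\eta]$ and divergence-free data $U_0\in C_c^\infty(\R^d)$ with $\|U_0\|_{L^2}\le\eta$ such that the solution of \eqref{GO} belongs to $C([0,T);H^m)$ for all $m$ and satisfies
\[
\sup_{0\le t<T}\|u(t)\|_{L^\infty}<\infty\qquad\text{and}\qquad\int_0^T\|j(t)\|_{L^\infty}\,dt=\infty .
\]
\end{theorem}

Theorem \ref{theo1} follows from a more precise statement. For $i\in\{2,3\}$, let $\varrho_i$ be the reflection of the $i$-th coordinate of $\R^3$. If $d=2$, then $\varrho_3$ acts trivially on $x$. We call $(u,E,B,j)$ \emph{symmetric} if
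\begin{equation}\label{sym}
f(\varrho_ix)=\varrho_if(x)\quad\text{for }f\in\{u,E,j\},\qquad B(\varrho_ix)=-\varrho_iB(x),\qquad i\in\{2,3\}.
\end{equation}
On the $x_1$-axis, symmetric fields have $B=0$ and $u,E,j$ parallel to $e_1$. If $d=2$, they also satisfy $u_3=E_3=j_3=B_1=B_2=0$ everywhere.

\begin{theorem}[Blow-up near a superluminal electron drift]\label{theo2}
Let the parameters be as in Theorem \ref{theo1}. Let $\bar U$ be a symmetric $H^\infty$ solution of \eqref{GO} whose electron velocity satisfies $\bar w_1(0,0)>c$. There is $T_0>0$ such that, for every $T\in(0,T_0]$ and $\eta>0$, one can find symmetric divergence-free data $U_0$ with the following properties.
\begin{enumerate}
\item[(i)] \textnormal{(The perturbation).} The difference $U_0-\bar U(0)$ is smooth, is supported in $\{|x|\le\eta\}$, and has $L^2$ norm at most $\eta$.
\item[(ii)] \textnormal{(Regularity before time $T$).} The solution with data $U_0$ belongs to $C([0,T);H^m)$ for all $m$, and $\|u(t)-\bar u(t)\|_{L^\infty}\le\eta$ for $t\in[0,T)$.
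\item[(iii)] \textnormal{(Blow-up along a light ray).} The function $t\mapsto j_1(t,cte_1)$ is bounded above on $[0,T)$, and
\[
\int_0^Tj_1(t,cte_1)\,dt=-\infty .
\]
In particular, $T$ is the maximal time of existence.
\end{enumerate}
\end{theorem}

\begin{remark}\label{re1}
Several comments are in order.
\begin{enumerate}
\item Strategy of proof: Take $c=\sigma=\kappa=1$ and move with speed one along $e_1$. The intensity $I$ of a short electromagnetic wave travelling in this direction obeys $\partial_tI=(w_1-1)I$, so the wave grows where the electrons are faster than light. In turn, the wave exerts a mean force on the electrons. Since their flow is incompressible, the response is nonlocal:
\[
w_1-1=v-R\,\partial_tI,\qquad R:=1-\partial_1^2\Delta^{-1},
\]
where $v$ is the value of $w_1-1$ without the wave. Let the packet be a thin sheet normal to $e_1$. Then $R\approx0$ on its profile, so the sheet grows without saturating. Now cut a much narrower slit in the sheet. On the profile of the slit $R\approx1$, and a jet runs through it. The time integral of $w_1-1$ in the slit exceeds $\int v\,dt$ by the gain in intensity of the sheet, however small the packet is. We place the next packet in the slit and repeat. Intensities that are logarithmic in the frequency suffice to make the initial amplitudes decay faster than any power of the frequency.

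\item The amplification of waves in a conductor moving faster than their phase speed is classical; see \cite{BS}. The layer-by-layer scheme is due to \cite{CMZ1,CMZ2}. Mean and oscillatory correctors of slowly increasing depth, with a smoothing between consecutive layers, are also used in \cite{ABC}. Our expansions are those of nonlinear geometric optics \cite{Rauch}. We control them under an instability by comparing the growth of quadratic sources with a bound on the linearized flow, following Grenier \cite{Grenier}. The new ingredient is the sheet with a slit (Lemma \ref{lem-env}).

\item For $d=2$ and $\alpha=1$, both the Hall term and the displacement current are needed. Without the first, solutions are global, as recalled above. Without the second, a field $B=be_3$ gives $j\times B=-\frac12\nabla b^2$. The system then splits into the planar Navier-Stokes equations and a linear advection-diffusion equation for $b$.

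\item The data are small in $L^2$ but not in $H^s$ for $s>\frac d2$, in agreement with \cite{KLN}. Their electron velocity exceeds $c$ somewhere. This is admissible for \eqref{GO}, but it lies outside the regime in which the model is derived. We make no claim about Hall-MHD itself, or about the Hall-Ohm law without the pressure $\pi_2$.
\end{enumerate}
\end{remark}

In Section \ref{sec:main} we deduce both theorems from a one-step statement, Proposition \ref{pro-step}, which is proved in Section \ref{sec:step}. Section \ref{sec:app} contains the linear estimates and the construction of the profile.

\section{Proofs of Theorems \ref{theo1} and \ref{theo2}}\label{sec:main}

Put $\ell:=(\sigma c)^{-1}$. We measure $x$, $t$, $u$, $(E,B)$ and $j$ in the units $\ell$, $\ell/c$, $c$, $1/\kappa$ and $1/(\kappa\ell)$, respectively. We then pass to the moving variable $z:=x-te_1$ and set $\D:=\partial_t-\partial_1$. After Ohm's law is used to rewrite the Lorentz force, \eqref{GO} becomes the following system for the divergence-free fields $V:=(U,j)=(u,E,B,j)$:
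\begin{equation}\label{sys}
\left\{\begin{aligned}
&\D u+\nu(-\Delta)^\alpha u+\PP\big[\dv(u\otimes u)+\gamma(j-E-u\times B)\big]=0,\\
&\D E-\nabla\times B+j=0,\qquad \D B+\nabla\times E=0,\\
&j-E-\PP(w\times B)=0,\qquad w=u-j.
\end{aligned}\right.
\end{equation}
Here $\gamma:=(\kappa c)^{-2}$, and $\nu$ now stands for $\nu/(c\ell^{2\alpha-1})$. For a symmetric solution on $[0,T]$ we have $B(t,0)=0$, and we define the \emph{drift} $v$ and the weight $\omega$ by
\begin{equation}\label{drift}
w(t,0)=(1+v(t))e_1,\qquad\omega(t):=\exp\Big\{-\frac12\int_t^Tv\,d\tau\Big\}.
\end{equation}

Fix a radial $\varphi\in C_c^\infty(\{|z|<1\})$ with integral one, and let $\varphi_h:=h^{-d}\varphi(\cdot/h)$. Choose $c_m\ge1$ such that $\|\varphi_h*f\|_{H^m}\le c_mh^{-m}\|f\|_{L^2}$ for $h\in(0,1]$. Let $T\in(0,1]$, $D\ge2$ and numbers $K_m\ge c_m$ be given. For $\Lambda\ge2$ and an integer $M\ge0$, we denote by $\mathcal S(\Lambda,M)$ the set of symmetric $H^\infty$ solutions of \eqref{sys} on $[0,T]$ such that, for all $t\in[0,T]$ and $m\ge1$,
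\begin{gather}
\|V(t)\|_{H^3}\le\Lambda,\qquad\|U(0)\|_{H^m}\le K_m\Lambda^m,\tag{S1}\label{S1}\\
\|u(t)\|_{L^4}+\|B(t)\|_{L^4}\le D-\frac1\Lambda,\qquad\|w(t)\|_{L^\infty}\le v(t)+D-\frac1\Lambda,\qquad v(t)\ge\frac1D+\frac1\Lambda,\tag{S2}\label{S2}\\
M\log\Lambda\le\int_0^Tv\,dt\le(M+1)\log\Lambda.\tag{S3}\label{S3}
\end{gather}

\begin{proposition}[Adding one packet]\label{pro-step}
There is $K=K(\alpha)\ge4$ and, for each $M\ge0$, a number $\Lambda_*(M)$ with the following property. Let $\Lambda\ge\Lambda_*(M)$, $V\in\mathcal S(\Lambda,M)$ and $M^\sharp\in\{M,M+1\}$. Then there are $V^\sharp\in\mathcal S(\Lambda^K,M^\sharp)$ and $A\ge\frac12M^\sharp\log\Lambda^K$ such that:
\begin{enumerate}
\item[(i)] $U^\sharp(0)-U(0)$ is supported in $\{|z|\le\Lambda^{-1}\}$, and $\|U^\sharp(0)-U(0)\|_{H^m}\le c_m\Lambda^{Km-1-M/2}$ for all $m\ge0$;
\item[(ii)] $\|V^\sharp(t)-V(t)\|_{H^3}\le\Lambda^K\omega(t)+\Lambda^{-1}$ and $\|u^\sharp(t)-u(t)\|_{L^\infty}\le\Lambda^{-1}$ on $[0,T]$;
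\item[(iii)] $|v^\sharp-(1+A\omega^2)v|\le\Lambda^{-1}$ on $[0,T]$.
\end{enumerate}
\end{proposition}

It is essential that $K$ does not depend on $M$.

\begin{proof}[Proof of Theorem \ref{theo2}]
We work with \eqref{sys} and argue in three steps.

\textbf{Step 1: The sequence of solutions.} By continuity, there is $T_0\le1$ such that $\bar V$ exists and has positive drift $\bar v$ on $[0,T_0]$. Fix $T\le T_0$. Choose $D\ge2$ so that
\[
\|\bar u\|_{L^4}+\|\bar B\|_{L^4}\le D-1,\qquad\|\bar w\|_{L^\infty}\le D-1,\qquad\bar v\ge\frac2D\qquad\text{on }[0,T],
\]
and let $K_m:=c_m+\|\bar U(0)\|_{H^m}$. Then $V^0:=\bar V$ belongs to $\mathcal S(\Lambda_0,0)$ for all large $\Lambda_0\ge\Lambda_*(0)$. Set $M_0:=0$ and $\Lambda_{n+1}:=\Lambda_n^K$. Let $M_{n+1}:=M_n+1$ if $\Lambda_{n+1}\ge\Lambda_*(M_n+1)$, and $M_{n+1}:=M_n$ otherwise. Then $\Lambda_n\ge\Lambda_*(M_n)$ for all $n$, and $M_n\to\infty$. Proposition \ref{pro-step} yields solutions $V^n\in\mathcal S(\Lambda_n,M_n)$, with drifts $v^n$ and weights $\omega_n$, and numbers $A_n\ge\frac12M_{n+1}\log\Lambda_{n+1}$.

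We take $\Lambda_0$ so large that $c_0\sum_n\Lambda_n^{-1}\le\min\{\eta,1\}$. By Proposition \ref{pro-step}-(i) and since $M_n\to\infty$, the data $U^n(0)$ converge in every $H^m$. Their limit $U_0$ satisfies Part (i) of the theorem.

\textbf{Step 2: Convergence before time $T$.} Fix $t<T$ and let $d_n:=\int_t^Tv^n\,d\tau$, so that $d_n\ge(T-t)/D$. Since $(\omega_n^2)'=v^n\omega_n^2$, Proposition \ref{pro-step}-(iii) gives
\[
d_{n+1}\ge d_n+A_n(1-e^{-d_n})-1\ge b_tM_{n+1}\log\Lambda_{n+1}-1,\qquad b_t:=\tfrac12\big(1-e^{-(T-t)/D}\big)>0 .
\]
Hence $\omega_n\le C\Lambda_n^{-b_tM_n/2}$ on $[0,t]$. By Proposition \ref{pro-step}-(ii), $V^n$ converges in $C([0,t];H^3)$. The limit $V$ solves \eqref{sys} on $[0,T)$ with data $U_0$, and it is an $H^\infty$ solution by Lemma \ref{lem-ohm}. Moreover, $\|u-\bar u\|_{L^\infty}\le\sum_n\Lambda_n^{-1}\le\eta$. This proves Part (ii).

\textbf{Step 3: Blow-up.} By Proposition \ref{pro-step}-(iii) we have $v^{n+1}\ge v^n-\Lambda_n^{-1}$. Thus the drift $v>0$ of $V$ satisfies $v\ge v^n-1$ on $[0,T)$ for every $n$, and
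\[
\int_0^Tv\,dt\ge M_n\log\Lambda_n-1\to\infty\qquad\text{as }n\to\infty .
\]
Since $j_1(t,0)=u_1(t,0)-1-v(t)$ and $u$ is bounded, Part (iii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo1}]
Let $\chi\in C_c^\infty(\R^d)$ be radial and equal to one near the origin. For \eqref{sys}, take
\[
\bar u(0)=\bar B(0)=0,\qquad\bar E(0)=-2\nabla\times\big(\chi(z/r)z_2e_3\big).
\]
These data are symmetric, and their $L^2$ norm is $O(r^{d/2})$. Ohm's law gives $\bar j(0)=\bar E(0)$, so $\bar w(0,0)=2e_1$. It remains to choose $r$ small and to apply Theorem \ref{theo2}.
\end{proof}

\section{Proof of Proposition \ref{pro-step}}\label{sec:step}

The proof has three parts. We first fix the scales and the profile of the new packet. We then construct approximate solutions of arbitrarily high order, and finally compare one of them with an exact solution.

\subsection*{Part I: Scales and profile}

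\textbf{Step 1: Parameters.} Constants $C$, including those implicit in $O(\cdot)$, are independent of $\Lambda$ and of $V\in\mathcal S(\Lambda,M)$. They may depend on $d,\alpha,\nu,\gamma,T,D,(K_m),M$, on the order of a derivative and on the number of correction steps. We always assume that $\Lambda$ is large in terms of finitely many such constants; this defines $\Lambda_*(M)$.

By Lemma \ref{lem-high}, with $L:=\Lambda^{20(\lceil2\alpha\rceil+1)}\ge\Lambda^{60}$,
\begin{equation}\label{back}
\|\partial_t^l\partial_z^\beta V\|_{H^2}\le CL^{1+l+|\beta|}\qquad\text{for all }l,\beta .
\end{equation}
The letter $k$ denotes exponents that may change from line to line but are \emph{absolute}. They depend neither on $M$, nor on the order of a derivative, nor on the number of corrections. Only finitely many of them occur. We set
\[
\rho:=L^{-k_0},\qquad\varepsilon:=\rho^{1/48},\qquad\mu:=2\alpha+2,\qquad\lambda:=\rho^{-2\mu-1},\qquad\Lambda^K:=\lambda^4,
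\]
where $k_0=k_0(\alpha)$ is so large that $\varepsilon L^{k+2\alpha}\le1$ for all these exponents $k$. The new packet will have size $\rho$ and frequency $\lambda$. Note that $K\ge4$ depends only on $\alpha$.

Let $G:=\int_0^Tv\,dt$, and define $A$ by
\begin{equation}\label{Adef}
\int_0^T(1+A\omega^2)v\,dt=G+A(1-e^{-G})=\Big(M^\sharp+\frac12\Big)K\log\Lambda .
\end{equation}
Since $T/D\le G\le(M+1)\log\Lambda$ and $K\ge4$, we have
\[
\frac12\Big(M^\sharp+\frac12\Big)K\log\Lambda\le A\le C\log\Lambda .
\]
We also record that $0<v\le C\Lambda$, that $\omega\le1$ is increasing, and that $\omega(0)\le\Lambda^{-M/2}$.

\medskip
\textbf{Step 2: The sheet with a slit.} Let $R$ be the Fourier multiplier with symbol $1-\xi_1^2/|\xi|^2\in[0,1]$. Thus $Rf$ is the first component of $\PP(fe_1)$. The next lemma is proved in Appendix C.

\begin{lemma}\label{lem-env}
Let $1\le A\le C_0\log\Lambda$, with $\Lambda$ large in terms of $C_0$. There are smooth functions $\zeta(s,Z)$, $q(s,Z)$ and $H(Z)$, defined for $s\le0$ and $Z\in\R^d$, such that with $I:=\zeta^2$
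\begin{equation}\label{env}
2\partial_s\zeta=q\zeta,\qquad q=1-R\,\partial_sI .
\end{equation}
Moreover, the following properties hold.
\begin{enumerate}
\item[(i)] $\zeta$ and $H$ are supported in $\{|Z|<1\}$. The function $\zeta$ is odd in $Z_2$ and even in $Z_3$, and $q$ is even in both variables. We have $0\le H\le H(0)=A$, $I\le2A$ and
\[
|\partial_s^l\partial_Z^\beta q|+e^{-s/2}|\partial_s^l\partial_Z^\beta\zeta|\le C\Lambda^{1+18|\beta|}\qquad\text{for all }l,\beta .
\]
\item[(ii)] $q\ge1-C\Lambda^{-4}$, and
\[
|q(1+I)-1-He^s|+|\PP(\partial_sI\,e_1)-(1-q)e_1|\le C\Lambda^{-4}.
\]
\end{enumerate}
\end{lemma}

From now on these functions are evaluated at $s=-\int_t^Tv\,d\tau$ and $Z=z/\rho$, so that $e^s=\omega^2$. Let $\theta\in\R/2\pi\mathbb Z$ be an auxiliary variable, and let $\langle\cdot\rangle$ denote the mean in $\theta$. We define
\begin{equation}\label{lead}
a_0:=\sqrt2\,\zeta\cos\theta\;e_2,\qquad J_0:=\PP(\partial_tI\,e_1),\qquad\hat v:=vq .
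\end{equation}
Then \eqref{env} gives
\begin{equation}\label{lead2}
\langle|a_0|^2\rangle=I,\qquad\hat v=v-J_0\cdot e_1,\qquad2\partial_ta_0=\hat va_0 .
\end{equation}

\subsection*{Part II: Approximate solutions of any order}

\textbf{Step 3: Classes of profiles.} Let $\partial^{l,\beta}:=(\rho^\mu\partial_t)^l(\rho L^{-1}\partial_z)^\beta$, and let $r>0$. The bounds below are required for all $l,\beta$ and $t\in[0,T]$, with constants as in Step 1.
\begin{itemize}
\item $f(t,z)\in\Rad(r)$ if $\|\partial^{l,\beta}f(t)\|_{L^2}\le C\rho^{d/2}r\,\omega(t)^2$.
\item $f(t,z)\in\Rad^{-1}(r)$ if the same bound holds with $H^{-1}$ in place of $L^2$.
\item $f(t,z)\in\Loc(r)$ if $\|(1+|z|/\rho)^{1/2}\partial^{l,\beta}f(t)\|_{L^2}\le C\rho^{d/2}r\,\omega(t)^2$.
\item $f(t,z,\theta)\in\Osc(r)$ if $f$ is a real trigonometric polynomial in $\theta$ of degree at most $C$, with $\langle f\rangle=0$, supported in $\{|z|\le\rho\}$, whose coefficients satisfy $\|\partial^{l,\beta}f_n(t)\|_{L^2}\le C\rho^{d/2}r\,\omega(t)$.
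\end{itemize}
Clearly $\Loc(r)\subset\Rad(r)\subset\Rad^{-1}(r)$ and $\dv\Rad(r)\subset\Rad^{-1}(r)$. We will use five further properties.

\emph{(a) Products.} By the Sobolev inequality at scale $\rho/L$, we have $|\partial^{l,\beta}f|\le CL^2r\omega^2$ for $f\in\Rad(r)$ and $|\partial^{l,\beta}f|\le CL^2r\omega$ for $f\in\Osc(r)$. Hence
\[
\Rad\cdot\Rad\subset\Rad,\qquad\Rad\cdot\Loc\subset\Loc,\qquad\Rad\cdot\Osc\subset\Osc,\qquad\Osc\cdot\Osc\subset\Osc+\Loc,
\]
where factors of sizes $r$ and $\tilde r$ give a product of size $L^2r\tilde r$.

\emph{(b) The background.} By \eqref{back},
\begin{equation}\label{back2}
|V|\le CL,\qquad|\nabla V|\le CL^2,\qquad|\partial^{l,\beta}V|\le C\rho L\quad\text{for }(l,\beta)\ne0 .
\end{equation}
So multiplication by a component of $V$ preserves $\Rad$, $\Loc$ and $\Osc$, with the loss of a factor $L$. Both $B$ and $w-(1+v)e_1$ vanish at $z=0$. In particular $|B|\le CL^2|z|^{1/2}$, and therefore
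\begin{equation}\label{gainB}
B\cdot\Osc(r),\ \big(w-(1+v)e_1\big)\cdot\Osc(r)\subset\Osc(\rho L^2r),\qquad B\cdot\Loc(r)\subset\Rad(\rho^{1/2}L^2r).
\end{equation}

\emph{(c) Singular integrals.} The operators $\PP$ and $R$ preserve $\Rad(r)$, $\Rad^{-1}(r)$ and $\Loc(r)$. For the last class we use Stein's theorem \cite{Stein}: singular integrals with smooth homogeneous kernels are bounded on $L^2(|z|^b\,dz)$ for $|b|<d$. We apply it with $b=0$ and $b=1$.

\emph{(d) Integrability.} If $f\in\Loc(r)$, H\"older's inequality gives
\begin{equation}\label{L85}
\|\partial^{l,\beta}f\|_{L^{8/5}}\le C\rho^{d/8}\rho^{d/2}r\omega^2 .
\end{equation}
Since $L^{8/5}\subset H^{-1}$, it follows that $\Loc(r)\subset\Rad^{-1}(\rho^{d/8}r)$.

\emph{(e) A localized current radiates little.} Let $J\in\Loc(r)$ be divergence-free, and solve
\[
\D\bar E-\nabla\times\bar B+J=0,\qquad\D\bar B+\nabla\times\bar E=0
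\]
with zero data. Then
\begin{equation}\label{free}
(\bar E,\bar B)\in\Rad(\rho^{1/16}Lr)=\Rad(\varepsilon^3Lr).
\end{equation}
Indeed, we have the Strichartz estimate \cite{GV}
\[
\|e^{it|\nabla|}f\|_{L^{16/(d-1)}_tL^{8/3}_x}\le C\|f\|_{\dot H^{(d+1)/16}} .
\]
Its dual, Duhamel's formula, interpolation and \eqref{L85} give
\[
\|(\bar E,\bar B)(t)\|_{L^2}\le C\sup_{\tau\le t}\big\||\nabla|^{\frac{d+1}{16}}J(\tau)\big\|_{L^{8/5}}\le C\Big(\frac L\rho\Big)^{\frac{d+1}{16}}\rho^{\frac d8}\rho^{\frac d2}r\,\omega(t)^2 .
\]
Here $\frac d8-\frac{d+1}{16}\ge\frac1{16}$. Space derivatives commute with the equations. Time derivatives are read off from the equations, and the factor $\rho^\mu$ absorbs the resulting losses.

\medskip
\textbf{Step 4: The ansatz.} A profile $f(t,z,\theta)$ will be evaluated at $\theta=\lambda z_1$. A tilde on a differential operator means that $\partial_1$ is replaced by $\partial_1+\lambda\partial_\theta$. On profiles with zero mean, $\partial_\theta^{-1}$ is the primitive with zero mean. We call a vector \emph{transverse} if it is orthogonal to $e_1$. For transverse $g$ and scalar $p$, both with zero mean, let
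\begin{align*}
\mathsf Cg&:=\lambda^{-1}\widetilde\nabla\times(\partial_\theta^{-1}g\times e_1)=g+\lambda^{-1}\nabla\times(\partial_\theta^{-1}g\times e_1),\\
\mathsf Gp&:=\lambda^{-1}\widetilde\nabla\partial_\theta^{-1}p=pe_1+\lambda^{-1}\nabla\partial_\theta^{-1}p .
\end{align*}

A \emph{state of size $r$} is a collection $X=(a,g,\pi,p,J,\bar u,\bar E,\bar B,\bar j)$ with the following properties.
\begin{itemize}
\item The vectors $a,g$ are transverse, $\pi,p$ are scalars, and $a,\partial_ta,g,\pi,p\in\Osc(r)$.
\item The fields $J\in\Loc(r)$ and $\bar u,\bar E,\bar B,\bar j\in\Rad(r)$ are divergence-free, $\bar u,\bar E,\bar B$ vanish at $t=0$, and
\begin{equation}\label{meanM}
\D\bar E-\nabla\times\bar B+J+\bar j=0,\qquad\D\bar B+\nabla\times\bar E=0 .
\end{equation}
\item Under \eqref{sym}, $\bar B$ transforms like $B$, the other vectors transform like $u$, and $\pi,p$ are invariant.
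\end{itemize}
All the operations below commute with the reflections, so we will not mention the last condition again.

With $\mathsf A:=\lambda^{-1}\partial_\theta^{-1}\mathsf Ca$, a state defines the perturbation
\begin{equation}\label{ansatz}
\begin{aligned}
u'&:=\bar u+\lambda^{-2\alpha}\mathsf Cg,&E'&:=\bar E-\widetilde\D\mathsf A,\\
B'&:=\bar B+\widetilde\nabla\times\mathsf A,&j'&:=J+\bar j+(\widetilde\D^2-\widetilde\Delta)\mathsf A,
\end{aligned}
\end{equation}
and we put $w':=u'-j'$. At $\theta=\lambda z_1$ these fields are divergence-free, and they solve the two Maxwell equations of \eqref{sys} \emph{exactly}. We have
\[
\widetilde\D^2-\widetilde\Delta=\partial_t^2-2\partial_t(\partial_1+\lambda\partial_\theta)-\partial_2^2-\partial_3^2\qquad\text{and}\qquad\lambda^{-1}\rho^{-2\mu}=\rho .
\]
Hence, modulo $\Osc(\rho r)$, the oscillating parts of $E'$, $B'$ and $j'$ are
\begin{equation}\label{osc}
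a,\qquad e_1\times a\qquad\text{and}\qquad-2\partial_ta .
\end{equation}

To preserve supports, we replace the fractional Laplacian on oscillating profiles by a differential operator. Fix an integer $n_0\ge2\alpha$, to be chosen in Step 8. Let $\mathcal T$ act as $(-\Delta)^\alpha$ on means. On the coefficient of $e^{in\theta}$, $n\neq0$, let its symbol be the Taylor polynomial of degree $n_0$ at $\xi=0$ of $|\xi+\lambda ne_1|^{2\alpha}$. Then
\begin{equation}\label{taylor}
\lambda^{-2\alpha}\mathcal Tg-|\partial_\theta|^{2\alpha}g\in\Osc(\rho r)\qquad\text{for }g\in\Osc(r).
\end{equation}

The \emph{residual} of $X$ is the pair $\mathcal N(X)=(\mathcal N_O,\mathcal N_F)$ given by
\begin{align*}
\mathcal N_O&:=j'-E'-w'\times B-w\times B'-w'\times B'+\mathsf G\pi,\\
\mathcal N_F&:=\widetilde\D u'+\nu\mathcal Tu'+\widetilde{\dv}\,(u\otimes u'+u'\otimes u+u'\otimes u')\\
&\qquad+\gamma(j'-E'-u'\times B-u\times B'-u'\times B')+\mathsf Gp,
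\end{align*}
with the convention that $\PP$ is applied to the means of both expressions. We write $\mathcal N(X)=\mathcal AX+\mathcal Q(X,X)$, where $\mathcal A$ is linear and, with the same convention,
\[
\mathcal Q(X,\check X):=\Big(-w'\times\check B',\ \widetilde{\dv}\,(u'\otimes\check u')-\gamma u'\times\check B'\Big).
\]
Let $\Res(r)$ be the class of pairs with divergence-free means in
\[
\big(\Osc(r)+\Rad(r)\big)\times\big(\Osc(r)+\Rad^{-1}(r)\big).
\]
The oscillating part of $u'$ carries the factor $\lambda^{-2\alpha}$, while $\widetilde{\dv}$ costs at most $\lambda$. So Step 3 gives
\begin{equation}\label{bil}
\mathcal Q(X,\check X)\in\Res(L^kr\check r)\qquad\text{for states of sizes }r\text{ and }\check r .
\end{equation}

\medskip
\textbf{Step 5: Principal parts.} We use three types of states.
\begin{itemize}
\item Type I: $g,\pi,p,\bar u,\bar j$ vanish. The state is determined by $(a,J)$, and $(\bar E,\bar B)$ satisfies \eqref{free}.
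\item Type II: $a,g,\pi,p,J$ vanish.
\item Type III: only $g,\pi,p$ may be nonzero.
\end{itemize}
In this step, $r$ denotes the size of the state in a linear expression, and the product of the two sizes in a bilinear one. An element of $\Res(\varepsilon^3L^kr)$ is called \emph{negligible}.

Let $X$ be of type III. By \eqref{taylor} and since $\alpha\ge1$,
\[
\mathcal AX=\big(\pi e_1,\ \nu|\partial_\theta|^{2\alpha}g+pe_1\big)+\text{negligible}.
\]
Moreover, $\mathcal Q(X,\check X)$ and $\mathcal Q(\check X,X)$ are negligible for every state $\check X$. Consequently, any residual $(fe_1,F)$ with $f,F\in\Osc(L^kr)$ is cancelled, up to negligible terms, by the type III state
\begin{equation}\label{remove}
\pi=-f,\qquad p=-F_1,\qquad g=-\nu^{-1}|\partial_\theta|^{-2\alpha}(F-F_1e_1).
\end{equation}
We call such a residual \emph{removable}. The sign $\approx$ will mean equality up to negligible and removable terms.

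Let $X$ be of type I, so that $u'=0$. The mean of the first component of $\mathcal AX$ is
\[
J-\bar E+\PP(J\times B-w\times\bar B),
\]
which equals $J$ up to negligible terms, by \eqref{gainB} and \eqref{free}. By \eqref{gainB} and \eqref{osc}, its oscillating part is, up to negligible terms,
\[
-2\partial_ta-a-(1+v)e_1\times(e_1\times a)=va-2\partial_ta .
\]
In the second component the oscillating part is removable. Its mean $\gamma(J-\bar E-\PP(u\times\bar B))$ is negligible by Step 3(d) and \eqref{free}. Thus
\begin{equation}\label{PI}
\mathcal AX\approx(J+va-2\partial_ta,\ 0).
\end{equation}

If $X$ and $\check X$ are both of type I, then up to negligible terms
\[
-w'\times\check B'=(J-2\partial_ta)\times(e_1\times\check a)=\big((J-2\partial_ta)\cdot\check a\big)e_1-J_1\check a .
\]
The oscillating multiple of $e_1$ is removable, and hence
\begin{equation}\label{PII}
\mathcal Q(X,\check X)\approx\Big(-2\PP\big(\langle\partial_ta\cdot\check a\rangle e_1\big)-J_1\check a,\ 0\Big).
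\end{equation}

Finally, let $X$ be of type I and $\check X$ of type II. In $\mathcal Q(X,\check X)+\mathcal Q(\check X,X)$, every mean term contains the field $\bar B$ of $X$ and is negligible by \eqref{free}, with one exception. The exception is $\PP(J\times\check B')$, which belongs to $\Loc(L^kr)$. Therefore
\begin{equation}\label{PIII}
\mathcal Q(X,\check X)+\mathcal Q(\check X,X)\approx(F,0)\qquad\text{for some }F\in\Loc(L^kr)+\Osc(L^kr).
\end{equation}

\medskip
\textbf{Step 6: The leading term.} By Lemma \ref{lem-env}-(i) and Step 3(c), the pair $(a_0,J_0)$ in \eqref{lead} defines a type I state of size $L^k$. By \eqref{PI}, \eqref{PII} and \eqref{lead2}, its residual is
\[
\approx\Big(J_0-\PP(\partial_tI\,e_1)+\hat va_0-2\partial_ta_0,\ 0\Big)=0 .
\]
Adding the type III state \eqref{remove}, we obtain a state $X_0$ of size $L^k$ with
\begin{equation}\label{res0}
\mathcal N(X_0)\in\Res(\varepsilon^3L^k)\subset\Res(\varepsilon^2).
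\end{equation}

\medskip
\textbf{Step 7: An approximate inverse.} Let $\mathcal LY:=\mathcal AY+\mathcal Q(X_0,Y)+\mathcal Q(Y,X_0)$. We claim that
\begin{equation}\label{inverse}
\text{for each }F\in\Res(r)\text{ there is a state }Y\text{ of size }L^kr\text{ with }\mathcal LY+F\in\Res(\varepsilon^3L^kr).
\end{equation}
The state $Y$ will be a sum of three states, one of each type.

\textbf{Step 7a: The mean part.} Write $F=(F_O,F_F)$. Let $(\bar u,\bar E,\bar B,\bar j)$ solve the linearized system \eqref{lin} with coefficients $(u,B,w)$, zero data and sources $f_1=-\langle F_F\rangle$, $f_2=-\langle F_O\rangle$. By \eqref{S2}, the growth factor in Lemma \ref{lem-lin} satisfies
\[
W(\tau,t)=\exp\Big\{\int_\tau^t\|w\|_{L^\infty}\Big\}\le C\,\frac{\omega(t)^2}{\omega(\tau)^2}.
\]
The sources carry the weight $\omega^2$. Hence Lemma \ref{lem-lin}-(i) gives
\begin{equation}\label{mean}
\|\partial^{l,\beta}(\bar u,\bar E,\bar B)\|_{L^2}+L^{-1}\|\partial^{l,\beta}\bar j\|_{L^2}\le C\rho^{d/2}r\,\omega^2
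\end{equation}
for $(l,\beta)=0$.

For $l=0$ we argue by induction on $|\beta|$. Applying $\partial^{0,\beta}$ to \eqref{lin} produces new sources. These are products of a scaled derivative of $V$ of positive order with a lower scaled derivative of the unknowns, or divergences of such products in $f_1$. By \eqref{back2} they are bounded by $C\rho L^2\rho^{d/2}r\omega^2$, and $\rho L^2\le1$. This proves \eqref{mean} for $l=0$.

We then use induction on $l$. The time derivatives of $(\bar u,\bar E,\bar B)$ are given by the evolution equations, and $\rho^\mu(L/\rho)^{2\alpha}L^k\le1$. For $\bar j$, we apply $\partial^{l,\beta}$ to the last equation of \eqref{lin} and use $\|S_B\|_{L^2\to L^2}\le1$ from Lemma \ref{lem-ohm}. The commutators again carry a factor $\rho L^2$. Thus \eqref{mean} holds for all $l,\beta$.

We have found a type II state $Y_{\rm II}$ of size $Lr$ with $\mathcal AY_{\rm II}=-\langle F\rangle$. By \eqref{PIII},
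\[
\mathcal LY_{\rm II}+F\approx(F_\perp+\bar F,\ 0),
\]
where $F_\perp\in\Osc(L^kr)$ is transverse and $\bar F\in\Loc(L^kr)$ is divergence-free.

\textbf{Step 7b: The linearized profile equations.} By \eqref{PI} and \eqref{PII}, a type I state $(a,J)$ cancels $(F_\perp+\bar F,0)$, in the sense of $\approx$, provided that
\begin{equation}\label{linenv}
2\partial_ta=\hat va-J_1a_0+F_\perp,\qquad J=\PP(\partial_th\,e_1)-\bar F,\qquad h:=2\langle a_0\cdot a\rangle .
\end{equation}
We solve this system backward in time. By Lemma \ref{lem-env} and since $L\ge\Lambda^{60}$,
\begin{equation}\label{slow}
\hat v\ge v-1,\qquad|\partial^{l,\beta}\hat v|+|\partial^{l,\beta}I|\le C\Lambda^{-1}\quad\text{for }(l,\beta)\ne0 .
\end{equation}
Define
\[
a^\flat(t):=-\frac12\int_t^T\exp\Big\{-\frac12\int_t^\tau\hat v\Big\}F_\perp(\tau)\,d\tau,\qquad\text{so that}\qquad2\partial_ta^\flat=\hat va^\flat+F_\perp .
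\]
By \eqref{slow}, the exponential and its scaled space derivatives are bounded by $C\omega(t)/\omega(\tau)$. Using the equation for the time derivatives, we get $a^\flat\in\Osc(L^kr)$.

Next, the operator $1+RI$, that is $f\mapsto f+R(If)$, is invertible on $L^2$. Indeed, $\sqrt IR\sqrt I$ is nonnegative, and so
\begin{equation}\label{RI}
(1+RI)^{-1}=1-R\sqrt I\,\big(1+\sqrt IR\sqrt I\big)^{-1}\sqrt I,\qquad\|(1+RI)^{-1}\|_{L^2\to L^2}\le1+\|I\|_{L^\infty}\le1+2A .
\end{equation}
By \eqref{slow}, $(1+2A)|\partial^{l,\beta}I|\le C$ for $(l,\beta)\neq0$. By induction on the order, $(1+RI)^{-1}$ therefore preserves the bounds defining $\Rad$, with or without the weight $\omega^2$. The loss is a single factor $1+2A\le L$. Set
\[
\chi:=-(1+RI)^{-1}\Big(2R\langle a_0\cdot a^\flat\rangle+\int_t^T\bar F_1\,d\tau\Big),\qquad a:=a^\flat+\frac12\chi a_0,
\]
and define $h$ and $J$ by \eqref{linenv}. Then $h=2\langle a_0\cdot a^\flat\rangle+I\chi$ and $\chi=-Rh-\int_t^T\bar F_1\,d\tau$. It follows that $\partial_t\chi=-J_1$. Together with \eqref{lead2}, this gives the first equation of \eqref{linenv}.

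It remains to check the sizes. We have $\|\partial^{l,\beta}\chi\|_{L^2}\le C\rho^{d/2}L^kr$. Hence $a\in\Osc(L^kr)$ and $h\in\Loc(L^kr)$. To estimate $\partial_th$ without losing a power of $\rho$, we use \eqref{linenv} and \eqref{lead2}, which imply
\[
\partial_th=\hat vh-IJ_1+\langle a_0\cdot F_\perp\rangle,\qquad(1+RI)J_1=R\big(\hat vh+\langle a_0\cdot F_\perp\rangle\big)-\bar F_1 .
\]
The second identity gives $J_1\in\Rad(L^kr)$. The first one then gives $\partial_th\in\Loc(L^kr)$. By \eqref{linenv} we conclude that $J\in\Loc(L^kr)$ and $\partial_ta\in\Osc(L^kr)$. Thus $(a,J)$ defines a type I state $Y_{\rm I}$ of size $L^kr$, and $\mathcal L(Y_{\rm I}+Y_{\rm II})+F\approx0$. Adding the type III state \eqref{remove} proves \eqref{inverse}.

\medskip
\textbf{Step 8: Iteration.} Suppose that $X_i-X_0$ has size $L^k\varepsilon^2$ and that $\mathcal N(X_i)\in\Res(\varepsilon^{i+2})$. This holds for $i=0$ by \eqref{res0}. Let $Y$ be given by \eqref{inverse} with $F=\mathcal N(X_i)$, and put $X_{i+1}:=X_i+Y$. Then
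\[
\mathcal N(X_{i+1})=\big(\mathcal N(X_i)+\mathcal LY\big)+\mathcal Q(X_i-X_0,Y)+\mathcal Q(Y,X_i-X_0)+\mathcal Q(Y,Y).
\]
By \eqref{inverse} and \eqref{bil}, the right-hand side belongs to $\Res(L^k\varepsilon^{i+4})\subset\Res(\varepsilon^{i+3})$. The exponents $k$ are the same at every step, so the induction continues.

Let $V'$ be the perturbation \eqref{ansatz} defined by $X_i$, evaluated at $\theta=\lambda z_1$, and set $V^\app:=V+V'$. The terms $\mathsf G\pi$ and $\mathsf Gp$ become gradients. Hence $V^\app$ solves \eqref{sys} with right-hand sides $\PP f_1$ in the first equation and $\PP f_2$ in the last one. Here $f_1$ and $f_2$ consist of the residual and of the error made in replacing $(-\Delta)^\alpha$ by $\mathcal T$. The symbol of the latter error is bounded by $C\lambda^{2\alpha}(|\xi|/\lambda)^{n_0+1}$ for all $\xi$. Therefore
\[
\|f_1\|_{H^2}+\|f_2\|_{H^3}\le C\lambda^3(\varepsilon^{i+2}+\rho^{n_0}).
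\]
We fix $N\ge2K(M+9)+4$ and choose $i$ and $n_0$, depending on $N$ but not on $\Lambda$, so that
\begin{equation}\label{err}
\|f_1\|_{H^2}+\|f_2\|_{H^3}\le\Lambda^{-N}\qquad\text{on }[0,T].
\end{equation}

\subsection*{Part III: The exact solution}

\textbf{Step 9: Bounds on the approximate solution.} The state $X_i$ has size $L^k$, and $X_i-X_0$ has size $L^k\varepsilon^2$. The state $X_0$ has $\bar u=\bar j=0$. Step 3(a), interpolation and the choice of $k_0$ give, for all $m\geq0$,
\begin{equation}\label{size}
\|V'(t)\|_{H^m}\le C\Lambda^{-2}\lambda^m\omega(t),\qquad\|u'\|_{L^\infty}+\|u'\|_{L^4}+\|B'\|_{L^4}\le C\Lambda^{-3}.
\end{equation}
In the same way, \eqref{osc} gives $w'=-J_0+2\partial_ta_0+O(\Lambda^{-3})$ in $L^\infty$. By Lemma \ref{lem-env}-(ii), \eqref{lead2} and $v\le C\Lambda$,
\[
w^\app=w+v(q-1)e_1+vq\,a_0+O(\Lambda^{-3}).
\]
For $|z|\ge\rho$ we have $a_0=0$ and $I=H=0$. Hence $q=1+O(\Lambda^{-4})$ and $w^\app=w+O(\Lambda^{-3})$ there. For $|z|\le\rho$, \eqref{drift} and \eqref{back2} give
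\[
w^\app=e_1+vq(e_1+a_0)+O(\Lambda^{-3}).
\]
Now $|e_1+a_0|^2\le1+2I\le(1+I)^2$, and $q(1+I)\le1+A\omega^2+C\Lambda^{-4}$. Using \eqref{S2} in the first region and $D\ge2$ in the second, we find
\begin{equation}\label{wapp}
\|w^\app\|_{L^\infty}\le(1+A\omega^2)v+D-\Lambda^{-1}+C\Lambda^{-3}.
\end{equation}
At $z=0$ we have $\zeta=0$ and $H=A$, so that
\begin{equation}\label{vapp}
w_1^\app(t,0)-1=(1+A\omega^2)v+O(\Lambda^{-3}).
\end{equation}

\medskip
\textbf{Step 10: The new data.} The means vanish at $t=0$. Thus $U'(0)$ is smooth, symmetric, divergence-free and supported in $\{|z|\le\rho\}$. We smooth it in order to obtain bounds whose constants do not depend on $M$. Let $\mathsf Mf:=\varphi_{\lambda^{-2}}*f$, let $n\ge N+4$ be an integer, and set
\[
U^\sharp(0):=U(0)+\big(1-(1-\mathsf M)^n\big)U'(0)=U(0)+\mathsf M\sum_{l=0}^{n-1}(1-\mathsf M)^lU'(0).
\]
The added term is supported in $\{|z|\le\rho+n\lambda^{-2}\}\subset\{|z|\le\Lambda^{-1}\}$. By \eqref{size} and $\omega(0)\le\Lambda^{-M/2}$, for all $m\ge0$,
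\begin{equation}\label{data}
\|U^\sharp(0)-U(0)\|_{H^m}\le c_m\lambda^{2m}\,C\|U'(0)\|_{L^2}\le c_m\lambda^{2m}\Lambda^{-1-M/2}.
\end{equation}
Here $C$ is independent of $m$. On the other hand,
\begin{equation}\label{data2}
\|U^\sharp(0)-U^\app(0)\|_{H^3}\le C\lambda^{-2n}\|U'(0)\|_{H^{n+3}}\le C\lambda^{3-n}\le\Lambda^{-N}.
\end{equation}

\medskip
\textbf{Step 11: Stability.} Let $V^\sharp$ be the maximal solution of \eqref{sys} with data $U^\sharp(0)$. The difference $\delta V:=V^\sharp-V^\app$ solves \eqref{lin} with coefficients $(u^\app,B^\sharp,w^\app)$ and sources $-f_1-\dv(\delta u\otimes\delta u)$ and $-f_2$. Put
\[
y(t):=\sup_{\tau\le t}\|\delta U(\tau)\|_{H^3},\qquad\Theta:=\Lambda^{K(M+9)}.
\]
As long as $y\le1$, the coefficients are bounded in $H^3$ by $\lambda^4=\Lambda^K$, and $\|u^\app\|_{L^4}+\|B^\sharp\|_{L^4}\le C$. By \eqref{wapp} and \eqref{Adef}, their growth factor satisfies $W(0,T)\le C\Lambda^{K(M+3/2)}$. Hence Lemma \ref{lem-lin}-(ii), \eqref{err} and \eqref{data2} give
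\[
y(t)\le\sup_{\tau\le t}\|\delta V(\tau)\|_{H^3}\le\Theta\big(\Lambda^{-N}+y(t)^2\big).
\]
Since $y(0)\le\Lambda^{-N}\le\Theta^{-2}\Lambda^{-4}$, a continuity argument shows that $y\le2\Theta\Lambda^{-N}$ throughout. By Lemma \ref{lem-ohm}, $V^\sharp$ is a symmetric $H^\infty$ solution on $[0,T]$, and
\begin{equation}\label{close}
\sup_{t\le T}\|V^\sharp(t)-V^\app(t)\|_{H^3}\le\Lambda^{-4}.
\end{equation}

\medskip
\textbf{Step 12: Conclusion.} Part (i) of the proposition follows from Step 10. Part (ii) follows from \eqref{size} and \eqref{close}, and Part (iii) from \eqref{vapp} and \eqref{close}. We finally check that $V^\sharp\in\mathcal S(\Lambda^K,M^\sharp)$.

For \eqref{S1}, we have $\|V^\sharp\|_{H^3}\le\Lambda+\lambda^3+1\le\Lambda^K$. For $m\ge1$, \eqref{data} gives
\[
\|U^\sharp(0)\|_{H^m}\le K_m\Lambda^m+c_m\lambda^{2m}\le K_m\Lambda^{Km}.
\]
For \eqref{S2}, note that $v^\sharp=(1+A\omega^2)v+O(\Lambda^{-3})$. By \eqref{size}, \eqref{wapp} and \eqref{close}, each of the three inequalities holds for $V^\sharp$ with $\Lambda^{-1}$ replaced by $\Lambda^{-1}-C\Lambda^{-3}$, which is at least $\Lambda^{-K}$. Finally, \eqref{S3} follows from \eqref{Adef}. This proves Proposition \ref{pro-step}. \qed

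\section{Appendix}\label{sec:app}

\subsection{Appendix A: Ohm's law and the linearized system}

Local well-posedness for \eqref{GO} was studied in \cite{KLN}. We include a short proof of the version used here, which covers all $\alpha\ge1$. For $d\le3$ and $|\beta|\ge1$, the embeddings $H^2\subset L^\infty$ and $H^1\subset L^4$ give
\begin{equation}\label{comm}
\|\partial^\beta(fg)-f\partial^\beta g\|_{L^2}\le C\|f\|_{H^{\max\{|\beta|,3\}}}\|g\|_{H^{|\beta|-1}} .
\end{equation}

\begin{lemma}\label{lem-ohm}
For $B\in H^3$, the map $j\mapsto j+\PP(j\times B)$ has an inverse $S_B$ on divergence-free $L^2$ fields, and
\[
\|S_Bf\|_{L^2}\le\|f\|_{L^2},\qquad(S_Bf,f)_{L^2}\ge0,\qquad\|S_Bf\|_{H^m}\le C\big(1+\|B\|_{H^{\max\{m,3\}}}\big)^m\|f\|_{H^m}.
\]
For divergence-free data in $H^m$, $m\ge3$, the system \eqref{sys} has a unique maximal solution in $C([0,T_*);H^m)$. The time $T_*$ does not depend on $m$, and $\|U(t)\|_{H^3}$ is unbounded if $T_*<\infty$. The symmetry \eqref{sym} is preserved.
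\end{lemma}

\begin{proof}
The operator $j\mapsto\PP(j\times B)$ is bounded and skew-adjoint on divergence-free $L^2$ fields, which gives the first two inequalities. The third follows a priori from \eqref{comm} by induction on $m$. The method of continuity, applied to $\tau B$ with $\tau\in[0,1]$, then gives invertibility on $H^m$.

By the resolvent identity, $U\mapsto j=S_B(E+\PP(u\times B))$ is smooth on $H^m$ and Lipschitz on bounded sets. The Maxwell group is unitary on $H^m$. The semigroup $e^{-t\nu(-\Delta)^\alpha}$ maps $H^{m-1}$ to $H^m$ with norm $O(t^{-1/(2\alpha)})$ for $t\le1$. So the contraction principle gives existence, uniqueness and the continuation criterion in $H^m$. By \eqref{tame} below, the $H^m$ norm stays bounded as long as the $H^3$ norm does. Symmetry follows from uniqueness.
\end{proof}

Given coefficients $(u,B,w)\in C([0,T];H^3)$ with $T\le1$, not necessarily related to each other, we consider the following system for divergence-free fields $U'=(u',E',B')$ and $j'$:
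\begin{equation}\label{lin}
\left\{\begin{aligned}
&\D u'+\nu(-\Delta)^\alpha u'+\PP\big[\dv(u\otimes u'+u'\otimes u)+\gamma(j'-E'-u'\times B-u\times B')\big]=\PP f_1,\\
&\D E'-\nabla\times B'+j'=0,\qquad\D B'+\nabla\times E'=0,\\
&j'-E'-\PP\big[(u'-j')\times B+w\times B'\big]=\PP f_2 .
\end{aligned}\right.
\end{equation}
If the coefficients, the sources and the data are smooth in time with values in $H^\infty$, the argument above gives a unique solution of the same kind on $[0,T]$. We set $W(\tau,t):=\exp\{\int_\tau^t\|w\|_{L^\infty}\}$.

\begin{lemma}\label{lem-lin}
Assume that $\|u\|_{L^4}+\|B\|_{L^4}\le D'$ on $[0,T]$. Then the following estimates hold with $C=C(D',\nu,\gamma)$.
\begin{enumerate}
\item[(i)] For $t\in[0,T]$,
\begin{align*}
\|U'(t)\|_{L^2}&\le CW(0,t)\|U'(0)\|_{L^2}+C\sup_{\tau\le t}W(\tau,t)\big(\|f_1(\tau)\|_{H^{-1}}+\|f_2(\tau)\|_{L^2}\big),\\
\|j'(t)\|_{L^2}&\le C\big(1+\|(B,w)(t)\|_{L^\infty}\big)\|U'(t)\|_{L^2}+\|f_2(t)\|_{L^2}.
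\end{align*}
\item[(ii)] If $\|(u,B,w)\|_{H^3}\le\Gamma$ on $[0,T]$, where $\Gamma\ge1$, then
\[
\sup_{t\le T}\|(U',j')\|_{H^3}\le C\Gamma^7W(0,T)\Big(\|U'(0)\|_{H^3}+\sup_{t\le T}\big(\|f_1\|_{H^2}+\|f_2\|_{H^3}\big)\Big).
\]
\end{enumerate}
\end{lemma}

The point of Part (i) is that the exponent in $W$ is $\int\|w\|_{L^\infty}$ with constant one.

\begin{proof}
In this proof $\|\cdot\|$ is the $L^2$ norm. The last equation of \eqref{lin} reads
\[
j'=S_BE'+S_B\PP(u'\times B+w\times B'+f_2).
\]
Let $\Xi:=\|w\|_{L^\infty}\|B'\|+\|u'\times B\|+\|f_2\|$. Lemma \ref{lem-ohm} gives $\|j'\|\le\|E'\|+\Xi$, which is the second estimate in (i). It also gives
\[
\frac12\frac d{dt}\big(\|E'\|^2+\|B'\|^2\big)=-(j',E')_{L^2}\le\|E'\|\,\Xi .
\]
We test the first equation with $\gamma^{-2}u'$. Since $u'\cdot(u'\times B)=0$ and $\|\nabla u'\|^2\le\|(-\Delta)^{\alpha/2}u'\|^2+\|u'\|^2$, we get
\begin{align*}
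\frac1{2\gamma^2}\frac d{dt}\|u'\|^2+\frac\nu{\gamma^2}\|\nabla u'\|^2
&\le\frac1\gamma\|u'\|\big(2\|E'\|+\Xi\big)+C\|u'\|^2\\
&\quad+C\big\||u||u'|\big\|\big(\|\nabla u'\|+\|B'\|\big)+C\|f_1\|_{H^{-1}}\|u'\|_{H^1}.
\end{align*}
Let $\mathcal E:=\gamma^{-2}\|u'\|^2+\|E'\|^2+\|B'\|^2$. The terms containing $w$ add up to
\[
\|w\|_{L^\infty}\|B'\|\big(\|E'\|+\gamma^{-1}\|u'\|\big)\le\|w\|_{L^\infty}\,\mathcal E .
\]
For the other terms we use
\[
\big\||u||u'|\big\|+\|u'\times B\|\le CD'\|u'\|^{1-d/4}\|\nabla u'\|^{d/4}
\]
and Young's inequality. The result is
\[
\frac12\frac{d\mathcal E}{dt}\le\big(\|w\|_{L^\infty}+C\big)\mathcal E+C\big(\|f_1\|_{H^{-1}}^2+\|f_2\|^2\big),
\]
and (i) follows from Gronwall's inequality.

For (ii), let $x_m:=\sup_tW(0,t)^{-1}\|(U',j')(t)\|_{H^m}$, and let $x$ be the bracket on the right-hand side of (ii). By (i), $x_0\le C\Gamma x$. We differentiate \eqref{lin} up to $m\le3$ times and keep the divergence form of the transport terms. By \eqref{comm} and (i), $x_m\le C\Gamma(x+\Gamma x_{m-1})$. Hence $x_3\le C\Gamma^7x$.
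\end{proof}

We apply this to a solution $V$ of \eqref{sys} with $\|V\|_{H^3}\le\Gamma$. For $|\beta|=m\ge1$, the derivative $\partial^\beta V$ solves \eqref{lin}. The sources are sums of products $\partial^{\beta'}V\,\partial^{\beta-\beta'}V$ with $0\ne\beta'\ne\beta$ and, in $f_1$, of divergences of such products. By the Gagliardo-Nirenberg inequalities, the $L^2$ norm of each product is at most $C\|\nabla V\|_{L^\infty}\|V\|_{H^{m-1}}$. Thus Lemma \ref{lem-lin}-(i) gives
\begin{equation}\label{tame}
x_m\le C\Gamma\big(\|U(0)\|_{H^m}+\Gamma x_{m-1}\big),\qquad x_m:=\sup_tW(0,t)^{-1}\|V(t)\|_{H^m},
\end{equation}
where $C$ depends only on $m,\nu,\gamma$ and on a bound for $\|u\|_{L^4}+\|B\|_{L^4}$.

\subsection{Appendix B: Higher derivatives and proof of \eqref{back}}

\begin{lemma}\label{lem-high}
Let $V\in\mathcal S(\Lambda,M)$ and $m_\alpha:=\lceil2\alpha\rceil+1$. Then
\[
\|\partial_t^l\partial_z^\beta V\|_{H^2}\le C\Lambda^{1+20(m_\alpha l+|\beta|)}\qquad\text{for all }l,\beta,
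\]
where $C$ may depend on $l,\beta,M$ but not on $\Lambda$ or $V$.
\end{lemma}

\begin{proof}
By \eqref{S1}, \eqref{S2} and \eqref{tame}, we have $x_m\le C\Lambda^{2m+1}$. By \eqref{S2} and \eqref{S3}, $W(0,T)\le C\Lambda^{M+1}$. Hence $\|V\|_{H^n}\le C\Lambda^{3n}$ for $n\ge M+2$. Interpolating with $\|V\|_{L^2}\le\Lambda$, we obtain
\begin{equation}\label{space}
\|V\|_{H^m}\le C\Lambda^{1+3m}\qquad\text{for all }m\ge0 .
\end{equation}

Call $n:=m_\alpha l+|\beta|$ the weighted order of $\partial_t^l\partial_z^\beta$. We show by induction on $n\ge1$ that
\begin{equation}\label{time}
\|\partial_t^l\partial_z^\beta U\|_{H^2}\le C\Lambda^{20n-10},\qquad\|\partial_t^l\partial_z^\beta j\|_{H^2}\le C\Lambda^{20n-5}.
\end{equation}
For $l=0$ this follows from \eqref{space}. Let $l\ge1$. The evolution equations bound $\partial_t^l\partial_z^\beta U$ by linear terms of weighted order at most $n-1$ and quadratic terms of total weighted order at most $n-2$. Since $H^2$ is an algebra, these are $O(\Lambda^{20(n-1)+1})$, which gives the first bound.

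Next, we apply $\partial_t^l\partial_z^\beta$ to $j+\PP(j\times B)=E+\PP(u\times B)$ and keep the top derivative of $j$ on the left. The right-hand side is then $O(\Lambda^{20n-9})$ in $H^2$. Since $\|S_B\|_{H^2\to H^2}\le C\Lambda^2$, the second bound follows. The lemma is a consequence of \eqref{S1} and \eqref{time}.
\end{proof}

\subsection{Appendix C: Proof of Lemma \ref{lem-env}}

Let $\delta:=\Lambda^{-9}$. In this subsection $f\lesssim g$ means $f\le C(\log\Lambda)^Cg$, uniformly for $s\le0$. The constant $C$ depends only on $C_0$ and on the order of the derivatives involved. If $d=2$, everything that refers to the third coordinate is omitted.

Fix an even $\phi\in C_c^\infty((-\frac12,\frac12))$ with $0\le\phi\le1$ and $\phi=1$ near $0$. Define
\[
\zeta_{\rm sh}:=\sqrt A\,\phi(Z_1/\delta)\phi(Z_2)\phi(Z_3),\qquad\zeta_0:=\operatorname{sgn}(Z_2)\big(1-\phi(Z_2/\delta^2)\big)\zeta_{\rm sh},
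\]
and put $H:=\zeta_{\rm sh}^2$ and $I_0:=\zeta_0^2\le H$. Thus $H$ is the sheet, and $I_0$ is the sheet with a slit. We look for
\[
\zeta=\zeta_0e^{(s+\psi)/2},\qquad q=1+\partial_s\psi,
\]
where $\psi(s,Z)$ solves
\begin{equation}\label{psi}
\psi+R\big(I_0(e^{s+\psi}-1)\big)=0 .
\end{equation}
Then \eqref{env} follows by differentiating in $s$.

\medskip
\textbf{Step 1: The multiplier in two scalings.} We use two sets of variables $y$, with dual variables $\eta$. To each we attach a function $\mathfrak m(\eta)$:
\begin{align*}
\text{sheet variables:}\quad y&=\Big(\frac{Z_1}\delta,Z_2,Z_3\Big),&\mathfrak m^2&:=\frac{\delta^2(\eta_2^2+\eta_3^2)}{\eta_1^2+\delta^2(\eta_2^2+\eta_3^2)};\\
\text{slit variables:}\quad y&=\Big(\frac{Z_1}\delta,\frac{Z_2}{\delta^2},Z_3\Big),&\mathfrak m^2&:=\frac{\delta^2\eta_1^2}{\eta_2^2+\delta^2\eta_1^2}.
\end{align*}
In sheet variables the symbol of $R$ equals $\mathfrak m^2$. In slit variables the symbol of $1-R$ is at most $\mathfrak m^2$. In both cases $\mathfrak m\le1$ and
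\[
\big\|\mathfrak m\,(1+|\eta|)^{-2}\big\|_{L^2}\le C\delta^{1/2},
\]
as one sees by integrating first in $\eta_1$ or in $\eta_2$, respectively. Therefore, if $f$ is supported in the unit cube in $y$ and all its derivatives are $\lesssim1$, then for every $m$
\begin{equation}\label{mult}
\|Rf\|_{H^m_y}\lesssim\delta^{1/2}\ \text{ in sheet variables},\qquad\|(1-R)f\|_{H^m_y}\lesssim\delta^{1/2}\ \text{ in slit variables}.
\end{equation}
The symbol of $f\mapsto\PP(fe_1)-(Rf)e_1$ has modulus $\sqrt{R(1-R)}\le\mathfrak m$. Hence, in either set of variables,
\begin{equation}\label{mult2}
\|\PP(fe_1)-(Rf)e_1\|_{L^\infty}\le C\delta^{1/2}\|f\|_{H^2_y}.
\end{equation}

\medskip
\textbf{Step 2: A perturbation argument.} In either set of variables, suppose that $Q\ge0$, that all $(s,y)$-derivatives of $Q$ are $\lesssim1$, and that $\|\partial_s^lf\|_{H^m_y}\lesssim\delta^{1/2}$ for all $l,m$. We claim that
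\begin{equation}\label{pert}
\vartheta+R\big(Q(e^\vartheta-1)\big)=f
\end{equation}
has a solution with $\|\partial_s^l\vartheta\|_{H^m_y}\lesssim\delta^{1/2}$ for all $l,m$.

By \eqref{RI} and Leibniz's rule, the norm of $(1+RQ)^{-1}$ on $H^m_y$ is $\lesssim1$. Hence
\[
\vartheta\mapsto(1+RQ)^{-1}\big(f-R(Q(e^\vartheta-1-\vartheta))\big)
\]
is a contraction on the ball of radius $\delta^{1/3}$ in $H^3_y$, for $\Lambda$ large. Its fixed point satisfies $\|\vartheta\|_{H^3_y}\lesssim\delta^{1/2}$. When \eqref{pert} is differentiated, the highest derivative of $\vartheta$ appears under the operator $1+RQe^\vartheta$, to which \eqref{RI} applies. Every other term is a derivative of $f$, or has a factor $e^\vartheta-1$ or a lower derivative of $\vartheta$. The claim follows by induction, first on $m$ using the Moser estimates, and then on $l$. The differentiations are justified by difference quotients. By uniqueness, $\vartheta$ is even in $Z_2$ and $Z_3$ if $Q$ and $f$ are.

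\medskip
\textbf{Step 3: The sheet.} We apply Step 2 in sheet variables with $Q=He^s$ and $f=(1-e^s)RH$, which is admissible by \eqref{mult}. This gives $\psi_1$ with
\begin{equation}\label{psi1}
\psi_1+R\big(H(e^{s+\psi_1}-1)\big)=0 .
\end{equation}
All derivatives of $\psi_1$ are $\lesssim\delta^{1/2}$ pointwise in sheet variables, and hence also in slit variables.

\medskip
\textbf{Step 4: The slit.} Define $\psi_*(s,Z)$ by the scalar equation
\begin{equation}\label{psistar}
\psi_*+I_0(e^{s+\psi_*}-1)=H(e^s-1),\qquad\text{and let}\qquad I_*:=I_0e^{s+\psi_*}.
\end{equation}
The left-hand side has derivative at least one with respect to $\psi_*$. Since $I_0\le H$ and $s\le0$, we have $-A\le\psi_*\le0$, with $\psi_*=0$ where $I_0=H$. In slit variables, $\psi_*$ and $I_*-He^s$ are therefore supported in the unit cube. By implicit differentiation, all derivatives of $\psi_*$ and $I_*$ in these variables are $\lesssim1$. Moreover,
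\begin{equation}\label{qstar}
I_*\le He^s,\qquad1+\partial_s\psi_*=\frac{1+He^s}{1+I_*}\ge1 .
\end{equation}

We write $\psi=\psi_*+\psi_1+\psi_2$ and $Q:=I_*e^{\psi_1}$. By \eqref{psistar},
\[
I_0(e^{s+\psi}-1)=Q(e^{\psi_2}-1)+H(e^{s+\psi_1}-1)+(I_*-He^s)(e^{\psi_1}-1)-\psi_* .
\]
In view of \eqref{psi1}, the equation \eqref{psi} is thus equivalent to
\[
\psi_2+R\big(Q(e^{\psi_2}-1)\big)=-(1-R)\psi_*-R\big((I_*-He^s)(e^{\psi_1}-1)\big).
\]
By \eqref{mult} and Step 3, the right-hand side and its $s$-derivatives are $\lesssim\delta^{1/2}$ in every $H^m_y$, in slit variables. Step 2 provides $\psi_2$ with the same bounds, and \eqref{psi} is solved.

\medskip
\textbf{Step 5: Verification of the estimates.} The statements on supports and parity hold by construction. We have $\psi\le1$, and each $Z$-derivative costs at most $\delta^{-2}=\Lambda^{18}$. Also $I=I_*e^{\psi_1+\psi_2}\le2A$. This proves Part (i).

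Next,
\[
|q-1-\partial_s\psi_*|+|I-I_*|\lesssim\delta^{1/2}=\Lambda^{-9/2}.
\]
With \eqref{qstar}, this gives the lower bound on $q$ and the bound on $q(1+I)-1-He^s$. Finally, we decompose
\[
I=He^{s+\psi_1}+\big[(I_*-He^s)e^{\psi_1}+Q(e^{\psi_2}-1)\big].
\]
The $s$-derivative of the first term is $\lesssim1$ in $H^2_y$ in sheet variables. That of the bracket is $\lesssim1$ in $H^2_y$ in slit variables. By \eqref{mult2} and $R\,\partial_sI=1-q$,
\[
|\PP(\partial_sI\,e_1)-(1-q)e_1|\lesssim\delta^{1/2}.
\]
This proves Part (ii). \qed

\end{document}
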